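\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Logarithmic relaxation of an elastic string in random media:\\
the barrier exponent is $1/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the growth law of an initially flat elastic string under Langevin
dynamics in a Gaussian random bond potential. At every positive temperature we
prove that the string is equilibrated below a length
$L(t)=(\log t)^{3+o(1)}$ and out of equilibrium above it. Its mean square
height difference at distance $r$ is $\min(r,\log^3t)^{4/3}$, up to a factor
$(\log t)^{o(1)}$. Barriers therefore grow as $L^{1/3+o(1)}$. The proof needs
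neither exact solvability nor a scaling hypothesis.
\end{abstract}

A line pinned by impurities approaches equilibrium by thermal activation. Huse
and Henley \cite{HH} proposed that the barriers at scale $L$ grow like the free
energy fluctuations, $U(L)\sim L^\theta$ with $\theta=1/3$, so that the
equilibrated length is $L(t)\sim(\log t)^{1/\theta}$. Numerical bounds on zero
temperature barriers support this picture \cite{MDK}, but the dynamical
evidence has been divided. Kolton, Rosso and Giamarchi \cite{KRG} simulated the
Langevin dynamics and found logarithmic growth with $\theta\approx0.49$. They
left open whether this reflects a different exponent or a correction to
$L^{1/3}$. Monthus and Garel \cite{MG} conjectured $\theta=1/2$, whereas Noh and
Park \cite{NP} measured $0.34\pm0.03$ in a lattice model. The rigorous work known
to us concerns equilibrium. The roughness exponent $\zeta=2/3$ is established for
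solvable polymers \cite{Sep}, and tilt symmetry with Gaussian concentration
gives $\zeta\le3/4$ for harmonic strings \cite{Mej,DEHP}.

Here we settle the question for the Langevin equation itself. As in \cite{KRG},
the longitudinal coordinate is discrete and the displacement is continuous. On a
ring of $N$ sites,
\begin{equation}\label{eom}
\gamma\,du_i=[c\,\Delta u_i-V_i'(u_i)]\,dt+\sqrt{2\gamma T}\,dW_i,
\qquad u_i(0)=0,
\end{equation}
where $\Delta u_i=u_{i+1}-2u_i+u_{i-1}$ and the $W_i$ are independent Brownian
motions. The $V_i$ are independent centered stationary Gaussian processes with
covariance $R(u-u')$. We assume that $R$ is smooth, $R(0)>0$, and $R$ is
nonincreasing on $[0,\infty)$ and zero beyond some $r_0$. (The simulations in
\cite{KRG} represent the short range potential by splines.)

We describe the relaxation by two quantities. The first is
\[
B(r,t)=\E\,[u_r(t)-u_0(t)]^2,
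\]
where $\E$ averages over all the randomness. For the second, fix the disorder
and take the law of $(u_0(t),\dots,u_\ell(t))$. Compare it with the law obtained
by keeping the two ends and redrawing the interior from the Gibbs distribution.
Let $\mathcal D(\ell,t)\in[0,1]$ be the disorder average of the total variation
distance between these two laws.

\begin{theorem}
Fix $\gamma,c,T>0$, a correlator $R$ as above, and $\eps,q>0$. There is $t_0$
such that for all $t\ge t_0$ and all $N\ge(\log t)^4$:
\begin{enumerate}
\item[(i)] $\mathcal D(\ell,t)\le(\log t)^{-q}$ for $\ell\le(\log t)^{3-\eps}$;
\item[(ii)] $\mathcal D(\ell,t)\ge1-(\log t)^{-q}$ for
$(\log t)^{3+\eps}\le\ell<N$;
\item[(iii)] for $1\le r\le N/2$,
\[
(\log t)^{-\eps}\le\frac{B(r,t)}{\min(r,\log^3t)^{4/3}}\le(\log t)^{\eps}.
\]
\end{enumerate}
\end{theorem}

Thus the largest $\ell$ with $\mathcal D(\ell,t)\le1/2$ is
$L(t)=(\log t)^{3+o(1)}$. At this same length the roughness $\zeta=2/3$ gives way
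to a plateau. The bounds are uniform in $N$, so they also apply when
$N\to\infty$ first.

The proof begins with equilibrium estimates, which show that displacing a point
of the string by $h$ changes the disorder free energy by about $\sqrt h$
(Lemmas~\ref{apriori}--\ref{lower}). The lower estimate produces traps that
confine the string (Proposition~\ref{trap}). The upper estimate bounds the
relaxation time of a segment (Proposition~\ref{poinc}). A bound on the entropy
production at a fixed time then gives local equilibrium.

We rescale so that $\gamma=c=T=1$, which preserves the assumptions on $R$, and
write $\lambda=\log t$. A quantity is \emph{negligible} in $\Lambda$ if it is
$O(\Lambda^{-q})$ for every $q$. An event holds \emph{with overwhelming
probability} (w.o.p.) if its complement has negligible probability. Constants
$C,c$ depend only on $R$ and on fixed exponents. We take $\eps\le1/4$, and
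parameters that tend to infinity are assumed large enough.

\bigskip
We start with a segment $I=[0,n]$ whose ends are held at $x$ and $y$. Let
$\mu_I^{x,y}$ be the law of the Brownian bridge from $x$ to $y$, reweighted by
$\exp[-\sum_{0<i<n}V_i(u_i)]$. At integer sites this is the Gibbs distribution,
and $\langle\cdot\rangle$ denotes its averages. Let $e^{-F_I(x,y)}$ be the mean
of the weight under the bridge, so that the partition function is
\[
Z_I(x,y)=(2\pi n)^{-1/2}\exp[-(x-y)^2/2n-F_I(x,y)].
\]
We also write $F_n,Z_n$. The law of the disorder is invariant under
$V_i\to V_i(\cdot+s_i)$ for any deterministic $s_i$. By this tilt symmetry,
$F_n$ is a stationary field on $\mathbb R^2$. Its law is also invariant under
$(x,y)\to(y,x)$ and $(x,y)\to(-x,-y)$, so its increments are symmetric random
variables. Our first estimate is the argument behind $\zeta\le3/4$
\cite{Mej,DEHP}.

\begin{lemma}\label{apriori}
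If $u$ is drawn from $\mu_I^{x,y}$ and $0\le j<j+m\le n$, then
\[
\PP\big(|u_{j+m}-u_j-m(y-x)/n|>a\,m^{3/4}\big)\le2e^{-ca^2}.
\]
\end{lemma}

\begin{proof}
Take a subsegment of length $l$ and a site inside it. Let $\xi$ be the deviation
of $u$ at that site from the chord of the subsegment. Under the free bridge,
$\xi$ has variance $\sigma^2\le l$, and its covariance with $u_i$ vanishes
outside the subsegment. The Cameron--Martin formula gives
$\langle e^{s\xi}\rangle=e^{s^2\sigma^2/2+F-\tilde F}$, where $\tilde F$ is the
free energy after deterministic shifts of the potentials inside the subsegment.
Given the other potentials, $F$ and $\tilde F$ have the same law, and each obeys
Gaussian concentration with variance $lR(0)$. With $\alpha=l^{-1/2}$ and
$s=a/\sigma^2$,
\[
\E\langle1_{\xi>a}\rangle\le\E\langle1_{\xi>a}\rangle^\alpha
\le e^{-\alpha a^2/2\sigma^2}\,\E e^{\alpha(F-\tilde F)}
\le e^{2R(0)-a^2/2l^{3/2}}.
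\]
The same holds for $-\xi$, so $\xi$ has sub-Gaussian norm at most $Cl^{3/4}$.
Now take nested segments from $[j,j+m]$ to $I$, of lengths $\min(2^km,n)$. The
slopes of consecutive chords differ by a variable of sub-Gaussian norm at most
$C(2^km)^{-1/4}$. Summing over $k$ proves the lemma.
\end{proof}

Draw $u$ from $\mu_I^{x,y}$ and $v$ from $\mu_I^{x',y'}$, independently in the
same disorder, with $x>x'$ and $y\ge y'$. Put $d=u-v$ and let $\tau$ be its first
zero. Exchanging the paths after $\tau$, as in \cite{KM}, gives
\begin{equation}\label{km}
\langle1_{\tau\le n}\rangle=\frac{Z_n(x,y')Z_n(x',y)}{Z_n(x,y)Z_n(x',y')}
=:e^{-Q},\qquad \E Q=\frac{(x-x')(y-y')}n ,
\end{equation}
where the mean follows from stationarity of $F_n$. Since $Q\ge0$,
\begin{equation}\label{mono}
y\mapsto Z_n(x,y)/Z_n(x',y)\quad\text{is nondecreasing for }x>x',
\end{equation}
and likewise with the two ends interchanged. Recall also that the difference of
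two free bridges of duration $m$, going from $a>0$ to $b>0$, has a zero with
probability $e^{-ab/m}$.

For $y=y'$ define
\begin{equation}\label{K}
K(x,x')=-\sum_{0<i<n}\Big(1-\frac in\Big)\langle R'(d_i)\rangle
=\sum_{0<i<n}\Big(1-\frac in\Big)\big\langle|R'(d_i)|\,1_{\tau>i}\big\rangle .
\end{equation}
The two sums agree because the exchange now preserves the law of the pair and
reverses the sign of $R'(d_i)$ on $\{\tau\le i\}$, while $R'(d_i)\le0$ on
$\{\tau>i\}$. We take this use of the exchange, and the integration by parts
below, from the work of Gu and Quastel on the KPZ equation \cite{GQ}; see also
\cite{GQX}.

\begin{lemma}\label{upper}
Let $D=F_n(x,y)-F_n(x',y)$ with $x>x'$. For every even $q\ge2$,
\begin{equation}\label{stein}
\E D^q=(q-1)\int_{x'}^x\E\big[D^{q-2}\,(K(x,z)+K(z,x'))\big]\,dz ,
\end{equation}
and $\|D\|_q\le C_{q,\eps}\,n^\eps(x-x')^{1/2}$ for every $\eps>0$.
\end{lemma}

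\begin{proof}
We have $\partial_zF_n(z,y)=\sum_i(1-i/n)\langle V_i'(u^z_i)\rangle$, where
$u^z$ denotes a string from $z$ to $y$. Jensen's and H\"older's inequalities show
that $e^{\pm F_n}$ and $\partial_zF_n$ have all moments. Gaussian integration by
parts, with $\E V_i'(a)V_i(b)=R'(a-b)$, gives
\begin{align*}
\E\big[D^{q-1}\langle V_i'(u_i^z)\rangle\big]
={}&(q-1)\,\E\big[D^{q-2}\langle R'(u^z_i-u^x_i)-R'(u^z_i-u^{x'}_i)\rangle\big]\\
&+\E\big[D^{q-1}\langle R'(u^z_i-\tilde u^z_i)-R'(0)\rangle\big].
\end{align*}
Here the strings are independent given $V$, and $\tilde u^z$ is a copy of $u^z$.
The last term vanishes because $R'$ is odd. Summing over $i$ and integrating over
$z$ gives (\ref{stein}).

To bound $K$, condition on the pair of strings at integer sites and put
$A=\max_i(d_{i+1}-d_i)^+$. If $\tau>i$ and $d_i\le r_0$, then $\tau\le i+1$ with
conditional probability at least $e^{-r_0(r_0+A)}$. The events
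$\{i<\tau\le i+1\}$ are disjoint, so
\[
0\le K\le\|R'\|_\infty\langle e^{r_0(r_0+A)}\rangle .
\]
The chord of $d$ has negative slope, so Lemma~\ref{apriori} gives
$\PP(A>a)\le4ne^{-ca^2}$. Hence $\|K\|_q\le C_qe^{C\sqrt{\log n}}$, uniformly in
the end values. H\"older's inequality in (\ref{stein}) finishes the proof.
\end{proof}

For $i<k<j$, the Gibbs density of $u_k$ given $u_i=x$, $u_j=y$ is proportional
to $e^{-\Phi^{x,y}}$, where
\begin{gather*}
\Phi^{x,y}(a)=\frac{(a-\bar a)^2}{2\sigma^2}+\Psi^{x,y}(a),\qquad
\sigma^2=\frac{(k-i)(j-k)}{j-i},\\
\Psi^{x,y}(a)=F_{[i,k]}(x,a)+V_k(a)+F_{[k,j]}(a,y),
\end{gather*}
and $\bar a$ is the height of the chord at $k$. Call a segment of length at most
$\Lambda$ \emph{$(\Lambda,\eps)$-good} if the following hold at all its sites and
for all its triples $i<k<j$.
\begin{enumerate}
\item[(G1)] $|V_k(a)|+|V_k'(a)|+|V_k''(a)|\le\log^{2/3}(\Lambda+|a|)$ for all $a$.
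\item[(G2)] For all arguments in $[-\Lambda^4,\Lambda^4]$,
\[
|\Psi^{x,y}(a)-\Psi^{x',y'}(a')|\le\Lambda^\eps(1+|x-x'|+|y-y'|+|a-a'|)^{1/2}.
\]
\item[(G3)] $\mu^{x,y}_{[i,j]}(|u_k-\bar a|>s)\le e^{-s^2/8\sigma^2}$ for
$|x|,|y|\le\Lambda^4$ and $s\ge\Lambda^\eps\sigma^{4/3}$.
\end{enumerate}

\begin{lemma}\label{good}
A given segment of length at most $\Lambda$ is $(\Lambda,\eps)$-good w.o.p.\ in
$\Lambda$.
\end{lemma}

\begin{proof}
The suprema of $V_k,V_k',V_k''$ on a unit interval have Gaussian tails, and a
union bound gives (G1). By Lemma~\ref{upper} and Kolmogorov's continuity
criterion, every moment of the oscillation of $F_I$ on a unit square is at most
$\Lambda^{o(1)}$. Apply Markov's inequality with a high moment, and sum over
subsegments $I$ and integer arguments. W.o.p., for all $I$ and all real arguments,
\[
|F_I(x,y)-F_I(x',y')|\le(\Lambda+|x|+|y|+|x'|+|y'|)^{\eps/10}
(1+|x-x'|+|y-y'|)^{1/2}.
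\]
This implies (G2). For $|x|,|y|\le\Lambda^4$ and all $\xi$ it also gives
\[
|\Psi^{x,y}(\bar a+\xi)-\Psi^{x,y}(\bar a)|
\le C\Lambda^{2\eps/5}(1+|\xi|)^{1/2+\eps/10}.
\]
Since $1/2\le\sigma^2\le\Lambda$, the right side is below $\xi^2/4\sigma^2$ for
$|\xi|\ge\Lambda^\eps\sigma^{4/3}$. Bound the normalization from below by the
contribution of $|\xi|\le1$. The probability in (G3) is then at most
$C\sigma\exp(C\Lambda^{2\eps/5}-s^2/4\sigma^2)$, and
$s^2/\sigma^2\ge\Lambda^{2\eps}/2$.
\end{proof}

We also need fluctuations of size $\sqrt h$ to occur. When a scale $n$ is
specified, $\Phi_k$ and $\Psi_k$ refer to the triple $(k-n,k,k+n)$. They depend
only on the $V_i$ with $|i-k|<n$, and the parabola is $(a-\bar a)^2/n$.

\begin{lemma}\label{lower}
Fix $0<\delta<1/10$ and $\eps>0$, and let $h=n^{2/3-\delta}$. For large $n$, any
fixed $x,y,a$, and either sign,
\[
\PP\Big(\pm[\Psi_k^{x,y}(a+h)-\Psi_k^{x,y}(a)]\ge n^{-\eps}\sqrt h\Big)
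\ge\tfrac12n^{-\eps}.
\]
\end{lemma}

\begin{proof}
The increment of $\Psi_k$ is a sum of three independent symmetric variables. By
stationarity it suffices to show, for $\eps<\delta/4$, that
\begin{equation}\label{low}
\PP\big(F_n(h,0)-F_n(0,0)\ge n^{-\eps}\sqrt h\big)\ge n^{-\eps}.
\end{equation}
We first work on a much longer segment, of length $n'=2n^4$. Take strings $u,v$
that start at $z\in[h/2,h]$ and at $0$, and both end at $0$. We claim that
$\E K(z,0)\ge n^{-o(1)}$, uniformly in $z$.

By Lemma~\ref{apriori}, both strings lie in $[-n^{3.1},n^{3.1}]$ at site $n^4$
with probability $1-o(1)$. Given such positions, (\ref{km}) and (\ref{mono}) bound
the probability of $\tau>n^4$ by the value of $Q$ on $[0,n^4]$ for the end values
$\pm n^{3.1}$. Its mean is $2zn^{-0.9}\to0$. So $\PP(\tau\le n^4)\to1$.

Fix an integer $m\ge2$ and put $A=C_0\sqrt{\log n}$, with $C_0$ large and
independent of $m$. By Lemma~\ref{apriori}, with probability $1-o(1)$ the
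oscillation of $d$ on each unit interval is at most $A$, and
$|d_{j+m^4}-d_j|\le Am^3$ for all $j$. For $j\le n^4$, let $\mathcal E_j$ be the
event that
\begin{itemize}
\item $j$ is the first integer with $d_j\le3A$, and $d_j\ge2A$ and $\tau>j$;
\item $|d_{j+m^4}|\le4Am^3$, and $|u|,|v|\le n^4$ at $j$ and $j+m^4$;
\item (G1) holds with $\Lambda=n'$.
\end{itemize}
These events are disjoint and have total probability $1-o(1)$. The event
$\mathcal E_j$ is determined by $V$ and the paths outside $(j,j+m^4)$. Condition
on these data, and let $\mathcal J\subset(0,r_0)$ be a compact interval of
positive length on which $R'<0$.

For free bridges on $[j,j+m^4]$, the variable $d_{j+m}$ is Gaussian, with mean at
most $7A$ in absolute value and variance in $[m,2m]$. It lies in $\mathcal J$
with probability at least $c_me^{-32A^2/m}$. In that case $d$ has no zero on
$[j,j+m]$ with probability $1-e^{-d_jd_{j+m}/m}\ge1/2$. The Gibbs weight involves
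fewer than $2m^4$ potentials. By (G1), its mean under the free bridges is at most
$n^{o(1)}$. It is at least $n^{-o(1)}$ unless a bridge leaves $[-2n^4,2n^4]$,
which has free probability below $e^{-n}$. Therefore
\[
\PP(\tau>j+m,\ d_{j+m}\in\mathcal J\mid\mathcal E_j)\ge n^{-32C_0^2/m-o(1)}.
\]
Insert this in (\ref{K}) and sum over $j$. As $m$ is arbitrary, the claim follows.

Let $D=F_{n'}(h,0)-F_{n'}(0,0)$. Lemma~\ref{upper} now gives
$\E D^2\ge hn^{-o(1)}$ and $\E D^4\le h^2n^{o(1)}$. By symmetry and the
Paley--Zygmund inequality, $D\ge n^{-\eps/2}\sqrt h$ with probability at least
$n^{-\eps/2}$.

We return to length $n$ by a comparison of the kind used in \cite{CP}. Put
$Y=n^{2/3+\delta/4}$. By (G3), w.o.p.\ $\mu^{0,0}_{[0,n']}(u_n\ge-Y)\ge1/2$.
Averaging over this measure and using (\ref{mono}),
\[
\frac{Z_{n'}(h,0)}{Z_{n'}(0,0)}
=\Big\langle\frac{Z_n(h,u_n)}{Z_n(0,u_n)}\Big\rangle
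\ge\frac12\,\frac{Z_n(h,-Y)}{Z_n(0,-Y)} .
\]
Hence $F_n(h,-Y)-F_n(0,-Y)\ge D-\log2-2hY/n$. Since
$hY/n=n^{-\delta/4}\sqrt h$, stationarity gives (\ref{low}).
\end{proof}

\bigskip
We now turn to the dynamics, and first show that the string cannot move far. We
hold it below a second string that is caught in traps. This is a thermal version
of the supersolutions used to prove pinning \cite{DDS}. Our traps become deeper
away from the origin, which makes the bound independent of $N$.

\begin{proposition}\label{trap}
Fix $0<\delta<1/10$ and $q>0$. For large integers $L$, all $N\ge8L$ and all $t$,
\[
\PP\big(|u_0(t)|>L^{2/3+\delta}\big)\le L^{-q}+(1+t)\exp(-L^{1/3-2\delta}).
\]
\end{proposition}

\begin{proof}
Put $\eta=\delta/10$. For each $j\ge0$ with $L_j=2^jL\le N/8$, set
\[
a_j=L_j^{2/3+\eta},\qquad n_j=\lfloor L_j^{1-\eta}\rfloor,\qquad
h_j=n_j^{2/3-\delta},\qquad U_j=n_j^{1/3-\delta}.
\]
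Call $k$ a trap of level $j$ if, at scale $n_j$,
\begin{equation}\label{trapdef}
\Phi_k^{x,y}(a_j+h_j)-\Phi_k^{x,y}(a_j)\ge U_j\quad\text{for all }x,y\le3a_j .
\end{equation}
By (\ref{mono}) it is enough to check $x=y=3a_j$. The parabola then contributes
at least $-4a_jh_j/n_j\ge-L_j^{-\delta/4}\sqrt{h_j}$. By Lemma~\ref{lower}, a
given site is a trap with probability at least $L_j^{-\eta/2}$. Sites spaced
$2n_j$ apart give independent trials. So each of the intervals
$\pm[L_j,3L_j/2]$ contains a trap of level $j$, except with probability
$\exp(-cL_j^{\eta/2})$.

Choose one trap in each interval, for every $j$. Assume also that all segments of
length at most $16L_j$ that meet $[-2L_j,2L_j]$ are $(16L_j,\eta/2)$-good. The
failure probabilities have a sum that is negligible in $L$. Fix such a disorder.

Let $\pi$ be the Gibbs measure of the ring, restricted to configurations $v$ with
$v_k\in[a_j,a_j+h_j]$ at each chosen trap $k$ of level $j$, and normalized. The
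traps cut the ring into arcs. An arc whose ends have lower level $j$ has length
between $L_j/2$ and $16L_j$, and its chord lies in $[a_j,2a_j]$. By (G3),
\begin{equation}\label{arc}
\pi(0\le v\le3a_j\text{ at all sites of the arc})\ge1-\exp(-L_j^{1/3}).
\end{equation}
At a trap $k$ of level $j$, condition on $v_{k\pm n_j}\in[0,3a_j]$. By
(\ref{trapdef}) and (G2), the top unit interval of $[a_j,a_j+h_j]$ has at most
$\exp(-U_j+CL_j^{\eta/2})$ times the mass of the bottom one. With (\ref{arc}),
this gives
\[
\pi(v_k>a_j+h_j-1)\le e^{-U_j/2}.
\]

Let $v(s)$ solve (\ref{eom}) with the same noise as $u$, with reflection at both
ends of the allowed intervals, and with initial law $\pi$. This process is
stationary. Take a smooth $\chi$ with values in $[0,1]$ that vanishes below
$a_j+h_j-1$ and equals $1$ near $a_j+h_j$. Reflection does not contribute to
It\^o's formula for $\chi(v_k)$. By optional stopping, the probability that $v_k$
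reaches its upper wall before time $t$ is at most
\[
\pi(\chi)+t\,\pi\big(|\chi''+\chi'\,(\Delta v_k-V_k')|\big)
\le(1+t)L_j^Ce^{-U_j/4}.
\]
Here we used Cauchy--Schwarz, with (G1) and (G3) for the second moment of the
drift.

Equation (\ref{eom}) preserves order, and the lower walls only push $v$ upward.
So if $v(0)\ge0$, then $u\le v$ until an upper wall is reached. Use (\ref{arc})
on all arcs at time $0$ and on the central arc at time $t$, and sum over $j$.
Since $U_j\ge L_j^{1/3-3\delta/2}$, we obtain $u_0(t)\le3a_0\le L^{2/3+\delta}$,
except with probability $\frac12(1+t)\exp(-L^{1/3-2\delta})$. The lower bound
follows by symmetry.
\end{proof}

Let $N\ge\lambda^4$ from now on. Taking $\delta$ small and
$L=\lfloor s^{1/(2/3+\delta)}\rfloor$ gives
\begin{equation}\label{tail}
\PP(|u_0(t)|>s)\le C_{q,\eps}\,s^{-q}
\qquad\text{for }\lambda^{2+\eps}\le s\le N^{2/3}.
\end{equation}
To pass to moments we need crude bounds. Duhamel's formula reads
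\[
u(s)=G(s)-\int_0^se^{(s-s')\Delta}V'(u(s'))\,ds',
\]
where $G$ is the Gaussian solution without disorder. The variable
$\sup_a|V_0'(a)|/\log(2+|a|)$ has all moments. Hence
$X=\sup_{s\le t}\|u_0(s)\|_q$ is finite, and
$\|V_0'(u_0(s))\|_q\le C\log(2+X)$. Minkowski's inequality and translation
invariance give $X\le C\sqrt t+Ct\log(2+X)$. Thus $X\le Ct\lambda$ and
$\|V_0'(u_0(s))\|_q\le C\lambda$. Integrating (\ref{eom}) over unit time intervals
and taking a union bound, we get
\begin{equation}\label{crude}
\sup_{s\le t}|u_0(s)|\le t^2\qquad\text{w.o.p.\ in $t$, uniformly in $N$.}
\end{equation}
The spectral gap of $-\Delta$ exceeds $N^{-2}$, so Duhamel's formula also gives
$\|u_r(t)-u_0(t)\|_8\le C\lambda N^3$. We use this on the event that $|u_0|$ or
$|u_r|$ exceeds $N^{2/3}$, and (\ref{tail}) otherwise. The result is
\begin{equation}\label{fourth}
\|u_r(t)-u_0(t)\|_4\le\lambda^{2+o(1)}\qquad\text{uniformly in $r$ and $N$.}
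\end{equation}

\bigskip
Next we bound the relaxation time of a segment $I=[0,\ell]$. We use the repeated
bisection of \cite{MDK}, with a two-scale variance decomposition as in
\cite{GOVW}. Bisect $I$ at integer midpoints down to single bonds. Each interior
site $k$ is the midpoint of one segment. Let $\xi_k$ be the deviation of $u_k$
from the chord of that segment. For fixed ends, the $\xi_k$ are affine coordinates
on the interior. Let $\Omega$ be the cube where all $|\xi_k|\le2\Lambda$.

\begin{proposition}\label{poinc}
Let $I$ be $(\Lambda,\eps)$-good and $|x|,|y|\le\Lambda$. Then
$\mu_I^{x,y}(\Omega^c)\le\Lambda e^{-\Lambda}$, and
$\hat\mu=\mu_I^{x,y}(\,\cdot\mid\Omega)$ satisfies
\[
\mathrm{Var}_{\hat\mu}f\le\exp(\Lambda^{2\eps}\ell^{1/3})
\int\sum_{0<i<\ell}(\partial f/\partial u_i)^2\,d\hat\mu .
\]
\end{proposition}

\begin{proof}
On $\Omega$ all $|u_i|\le\Lambda^2$. Applying (G3) to the midpoints in order of
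generation gives the first assertion. It applies equally to every segment of the
bisection, with any end values that occur in $\Omega$. For such a segment $I'$,
let $P(I')$ be the supremum, over these end values, of the Poincar\'e constant of
its conditioned measure in the coordinates $\xi$.

The midpoint coordinate $\xi$ of $I'$ has a density $\rho$ on
$[-2\Lambda,2\Lambda]$. It is proportional to $e^{-\Phi(\bar a+\xi)}$ times a
factor in $[1/2,1]$ due to the conditioning. If $s$ lies between $0$ and $s'$,
then (G2) gives the barrier bound
\[
\Phi(\bar a+s)-\Phi(\bar a+s')
\le\Lambda^\eps\sqrt{1+|s'-s|}-\frac{(s'-s)^2}{2\ell}
\le U:=C\Lambda^{4\eps/3}\ell^{1/3}.
\]
So $\rho(s')\le2e^U\rho(s)$. By Cauchy--Schwarz, every $g$ satisfies
\[
\mathrm{Var}_\rho\,g\le\int[g(s')-g(0)]^2\rho(s')\,ds'
\le8\Lambda^2e^U\int g'^2\rho .
\]
Take for $g$ the conditional mean of $f$ given $\xi$. Then $g'$ is the conditional
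mean of $\partial_\xi f$ minus $\mathrm{Cov}(f,\partial_\xi H\mid\xi)$, where $H$
is the energy. There is no boundary term because $\Omega$ is a cube. By (G1),
$|\partial_\xi H|\le\Lambda^4$ on $\Omega$, so the squared covariance is at most
$\Lambda^8\,\mathrm{Var}(f\mid\xi)$. Given $\xi$, the two halves $I_1,I_2$ of $I'$
are independent. Tensorization and the law of total variance give
\[
P(I')\le\Lambda^{11}e^U\max\{1,P(I_1),P(I_2)\}.
\]
Iterate $\lceil\log_2\ell\rceil$ times, and use
$|\nabla_\xi f|^2\le\ell^2|\nabla_uf|^2$.
\end{proof}

Inside the ring, the ends of a segment keep moving. We therefore deduce local
equilibrium from small entropy production, following the idea of \cite{GPV}. That
method controls time averages. To reach a fixed time we use the following theorem
of Liskevich and Perelmuter \cite{LP}; see \cite{Bak} for diffusions. A symmetric
sub-Markovian semigroup extends to a holomorphic semigroup of contractions on
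$L^p$, $1<p<\infty$, in the sector $|\arg z|<\arccos|1-2/p|$. By Cauchy's
estimate, its generator satisfies
\begin{equation}\label{analytic}
\|\mathcal Le^{t\mathcal L}\|_{p\to p}\le\frac p{2t\sqrt{p-1}} .
\end{equation}

\begin{proof}[Proof of part (i)]
Let $I=[0,\ell]$. We first reduce to a ring of bounded size with bounded
potentials. Close the $N'=\min(N,\lceil t^{5/4}\rceil)$ sites nearest the origin
into a ring. Replace $V_i(a)$ by $\tilde V_i(a)=V_i(a)\chi(a/t^2)$, where $\chi$
is smooth, equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Let $\tilde u$
be the resulting process, which also satisfies (\ref{crude}). The event
$\mathcal K$ that all $\tilde V_i,\tilde V_i',\tilde V_i''$ are bounded by
$\lambda$ is translation invariant and holds w.o.p.\ in $t$.

Define $w$ on the small ring by setting $w=u$ on $I$ and solving the equation of
$\tilde u$, with the same noise, outside $I$. By (\ref{crude}) and the maximum
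principle, w.o.p.\ $|u_i|\le t^2$ and $|w_i|\le Ct^2$ on these $N'$ sites up to
time $t$. If $N'=N$, then $w=u$ on this event. Otherwise $e=u-w$ satisfies, on
$\mathcal K$ and away from the point where the ring was closed,
\[
|e_i(s)|\le(4+\lambda)\int_0^s\max_{|j-i|\le1}|e_j(s')|\,ds' .
\]
Iterating $m=\lfloor N'/4\rfloor$ times bounds $|e_{-1}|$ and $|e_{\ell+1}|$ by
$Ct^2[(4+\lambda)t]^m/m!<e^{-t}$. So $w$ solves the equation of $\tilde u$ with an
extra adapted drift on $I$, which w.o.p.\ stays below $e^{-t}$. Switch this drift
off if it reaches $e^{-t}$, and apply Girsanov's theorem and Pinsker's inequality.
The laws of $u(t)$ and $\tilde u(t)$ on $I$, given $V$, are then at negligible
mean total variation distance. It is enough to treat $\tilde u$.

We now bound the entropy production on $\mathcal K$. Let $\tilde H$ be the energy
of the small ring and $d\nu=e^{-\tilde H}du$. The generator
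$\mathcal L=\sum_i(\partial_i^2-\partial_i\tilde H\,\partial_i)$ is symmetric for
this $\sigma$-finite measure. Let $f_s$ be the density of $\tilde u(s)$ with
respect to $\nu$, and put
\[
M=10N'\lambda,\qquad p=1+1/M .
\]
Conjugating $-\mathcal L$ by $e^{-\tilde H/2}$ gives a Schr\"odinger operator with
potential $\frac14|\nabla\tilde H|^2-\frac12\sum_i\partial_i^2\tilde H
\ge-N'(2+\lambda)/2$. By symmetry and the Feynman--Kac formula,
\[
\int f_1^2\,d\nu=f_2(0)\le e^{\tilde H(0)+N'(2+\lambda)}\le e^M .
\]
Jensen's inequality for the probability measure $f_1\nu$ gives
$\int f_1^p\,d\nu\le e$. Hence $\int f_t^p\,d\nu\le e$, and (\ref{analytic}) gives
$\|\mathcal Lf_t\|_{L^p(\nu)}\le C\sqrt M/t$.

Set $\phi=\log^+(e^Mf_t)$ and $g=(\sqrt{f_t}-e^{-M/2})^+$. Both are Lipschitz
functions of $f_t$ that vanish at zero, so they lie in the domain of the Dirichlet
form. Since $\phi\le eMf_t^{p-1}$, its norm in the dual of $L^p(\nu)$ is at most
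$CM$. Therefore
\[
4\int|\nabla g|^2d\nu=-\int\phi\,\mathcal Lf_t\,d\nu\le CM^{3/2}/t .
\]
By translation invariance, each site carries a fraction $1/N'$ of this on average:
\begin{equation}\label{fisher}
\E\Big[1_{\mathcal K}\int(\partial_ig)^2d\nu\Big]
\le C\lambda^{3/2}\sqrt{N'}/t\le t^{-1/3}.
\end{equation}
Also $0\le f_t-g^2\le\min(f_t,2e^{-M/2}\sqrt{f_t})$. The cube $[-t^2,t^2]^{N'}$
has $\nu$-measure at most $e^{M/2}$, so the integral of $f_t-g^2$ over it is at
most $2e^{-M/4}$. The integral over its complement has negligible mean by
(\ref{crude}).

Finally, take $\Lambda=\lambda^3$. W.o.p.\ $I$ is $(\Lambda,\eps/100)$-good. As
$\ell\le\lambda^{3-\eps}$, the constant in Proposition~\ref{poinc} is then
$t^{o(1)}$. Let $S$ be the set of configurations with $|u_0|,|u_\ell|\le\Lambda$
and with the interior of $I$ in $\Omega$. It contains all those with
$\max_I|u_i|\le\Lambda$. By (\ref{tail}) and the comparison with $u$, the
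probability of $\tilde u(t)\notin S$ is negligible in $\lambda$.

On $S$, the conditional law of the interior under $\nu$ is $\hat\mu$. Let $\bar g$
be the average of $g$ over the interior under $\hat\mu$. By Cauchy--Schwarz and
Proposition~\ref{poinc},
\[
\int_S|g^2-\bar g^2|\,d\nu\le2\Big(\int_S(g-\bar g)^2d\nu\Big)^{1/2}
\le t^{o(1)}\Big(\sum_{0<i<\ell}\int(\partial_ig)^2d\nu\Big)^{1/2}.
\]
By (\ref{fisher}), the mean of the right side on $\mathcal K$ is at most
$t^{-1/6+o(1)}$. So $f_t\nu$ is at negligible mean distance from $1_S\bar g^2\nu$.
Under the latter measure the interior has conditional law $\hat\mu$, which is
within $\Lambda e^{-\Lambda}$ of the Gibbs law. Redrawing the interior does not
increase distances, so $\mathcal D(\ell,t)$ is negligible in $\lambda$.
\end{proof}

\bigskip
To finish, we need a test that distinguishes an equilibrated string from one that
is unrelated to the disorder. Fix a small $\delta>0$. For $I=[0,\ell]$ with
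$\lambda^\eps\le\ell\le\Lambda:=\lambda^4$, set
\[
n=\lfloor\ell^{1-\delta}\rfloor,\qquad h=n^{2/3-\delta},\qquad
U=n^{1/3-\delta},\qquad b=n^{2/3-3\delta}.
\]
Let $\Gamma(u)$ be the largest free energy gained by moving one point by $\pm h$:
\[
\Gamma(u)=\max_{k,\pm}\big[\Phi_k^{x,y}(u_k)-\Phi_k^{x,y}(u_k\pm h)\big],
\qquad(x,y)=(u_{k-n},u_{k+n}),
\]
where $k$ runs over the multiples of $2n$ in $[2n,\ell-2n]$.

\begin{lemma}\label{gain}
\begin{enumerate}
\item[(a)] $\mu_I^{x,y}(\Gamma\ge U/2)\le2\ell e^{-U/2}$ for all $x,y$.
\item[(b)] If $v$ is independent of the disorder in the interior of $I$, then
$\PP(\Gamma(v)<U)\le\exp(-\ell^{\delta/2})$.
\item[(c)] W.o.p.\ in $\lambda$, we have $|\Gamma(u)-\Gamma(v)|\le U/2$ for all
$u,v$ such that $|u_i|\le\Lambda$ and $|u_i-v_i|\le b$ at the multiples of $n$
in $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), condition on $u_{k\pm n}$. Where $\Phi_k(a)-\Phi_k(a\pm h)\ge U/2$, we
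have $e^{-\Phi_k(a)}\le e^{-U/2}e^{-\Phi_k(a\pm h)}$. Integrate over $a$, and sum
over $k$ and the sign.

For (b), condition on $v$, and at each $k$ move towards the chord. The parabola
increases by at most $h^2/n\le U$. By Lemma~\ref{lower}, $\Psi_k$ decreases by at
least $2U$ with probability at least $\frac12n^{-\delta/4}$. There are at least
$\ell^\delta/3$ independent trials.

For (c), suppose that $I$ is $(\Lambda,\eps')$-good. By (G2), the difference is at
most $4hb/n+C\Lambda^{\eps'}\sqrt b$. This is below $U/2$ for small $\eps'$.
\end{proof}

\begin{proof}[Proof of part (ii)]
Take $\ell=\lceil\lambda^{3+\eps}\rceil$, and $\delta$ so small that
$b\ge\lambda^{2+\eps/3}$. By (\ref{tail}), w.o.p.\ $|u_i(t)|\le b$ on $I$. By
Lemma~\ref{gain}(b), w.o.p.\ the flat string has $\Gamma\ge U$. So
$\Gamma(u(t))\ge U/2$ w.o.p., by (c). After redrawing $I$, or any longer segment
containing it, this event has negligible probability by (a).
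\end{proof}

\begin{proof}[Proof of part (iii)]
It suffices to obtain the bounds with $\lambda^{\pm C\eps}$. Put
$\ell_0=\lfloor\lambda^{3-\eps}\rfloor$. For $r\ge\ell_0$ the upper bound follows
from (\ref{fourth}). For $r<\ell_0$, apply part (i), then (G3) to the triple
$(0,r,\ell_0)$, and then (\ref{tail}). W.o.p.,
\[
|u_r(t)-u_0(t)|\le\frac r{\ell_0}|u_{\ell_0}(t)-u_0(t)|+\lambda^\eps r^{2/3}
\le C\lambda^{2\eps}r^{2/3}.
\]
The exceptional event contributes negligibly to $B$, by (\ref{fourth}).

For the lower bound, suppose first that $r\ge\lambda^\eps$, and put
$\ell=\min(r,\ell_0)$. The segments $I=[0,\ell]$ and $I'=[r,r+\ell]$ have disjoint
interiors. We identify configurations on $I'$ with their translates on $I$, and
always compute $\Gamma$ in the disorder of $I$. For fixed $x,y$,
Lemma~\ref{gain}(b) gives
\[
\E\,\mu_{I'}^{x,y}(\Gamma<U)\le\exp(-\ell^{\delta/2}).
\]
The derivative of $\mu_{I'}^{x,y}(\Gamma<U)$ in $x$ is the covariance of the
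indicator with the first interior coordinate. If $I'$ is good and
$|x|,|y|\le\Lambda$, then (G3) bounds it by $3\Lambda$. The same holds for $y$.
A grid of mesh $\exp(-\ell^{\delta/2}/4)$ therefore shows that
\[
\E\sup_{|x|,|y|\le\Lambda}\mu_{I'}^{x,y}(\Gamma<U)
\]
is negligible. Let $v_i=u_{r+i}(t)$. By part (i) on $I'$ and (\ref{tail}),
w.o.p.\ $\Gamma(v)\ge U$. By part (i) on $I$ and Lemma~\ref{gain}(a), w.o.p.\
$\Gamma(u(t))<U/2$. Lemma~\ref{gain}(c) then forces $|u_{r+i}(t)-u_i(t)|>b$ at one
of the at most $2\ell^\delta$ multiples of $n$ in $I$. By translation invariance,
\[
B(r,t)\ge\frac{b^2}{4\ell^\delta}\ge\ell^{4/3-10\delta}.
\]
Taking $\delta\le\eps$ gives the required bound.

If $r<\lambda^\eps$, apply part (i) to $[-1,r]$. Given the other sites, the Gibbs
density of $u_0$ is proportional to $e^{-(a-\bar a)^2-V_0(a)}$. By (G1) and
(\ref{tail}), this density is w.o.p.\ bounded by $\lambda^{o(1)}$. Hence
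$B(r,t)\ge\lambda^{-o(1)}\ge r^{4/3}\lambda^{-2\eps}$.
\end{proof}

\bigskip
The theorem decides between the growth laws compared in \cite{KRG}. For the
dynamics (\ref{eom}), a power law $L(t)\sim t^{1/z}$ cannot persist at any
positive temperature. If the barrier is defined through the equilibration time by
$t(L)=\exp[U(L)/T]$, then $U(L)=L^{1/3+o(1)}$. Summing (iii) over $r$ shows that
the width of the string is $(\log t)^{2+o(1)}$. The value $\theta=1/2$ is thus
excluded for this model, and a fitted $\theta\approx0.49$ can only be an effective
exponent. We have not determined the factor $L^{o(1)}$. In particular, our
estimates do not decide whether it is a constant or the power of $\log L$
considered in \cite{MDK,KRG}.

\end{document}
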